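\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Hess}{\mathrm{Hess}\,}
\begin{document}

\title{The Slopes of Negatively Curved Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The slope of a closed oriented negatively curved 4-manifold is the ratio $\sigma/\chi$ of its signature to its Euler characteristic. The Miyaoka--Yau inequality $\chi\geq 3|\sigma|$ holds if the metric is K\"ahler, and also if it is quarter-pinched. We prove that it fails for Riemannian metrics of negative sectional curvature in general. More precisely, there is $\delta>0$ such that every rational number in $[-\frac13-\delta,\frac13+\delta]$ is the slope of infinitely many closed negatively curved 4-manifolds, all with the same curvature bounds. The examples are obtained by smoothing singular quotients and branched covers of complex hyperbolic surfaces. The smoothing rests on a lemma, valid in all dimensions, that fills a negatively curved funnel with any convex negatively curved manifold having the right boundary.
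\end{abstract}

\noindent{\bf\large Section 0. Introduction.}

How large can the signature of a negatively curved 4-manifold be, compared with its Euler characteristic? A closed oriented Riemannian 4-manifold $N$ with sectional curvature $K<0$ has $\chi(N)>0$, by a theorem of Milnor \cite{Ch}. So we can define its {\it slope} $\sigma(N)/\chi(N)$ and ask which slopes occur. Reversing the orientation changes the sign of the slope.

Real hyperbolic manifolds have slope $0$, and complex hyperbolic surfaces have slope $1/3$. The K\"ahler examples of Mostow--Siu \cite{MS}, Zheng \cite{Z} and Stover--Toledo \cite{ST} have slope less than $1/3$. Ontaneda's Riemannian hyperbolization \cite{O2}, which depends on the normal smoothings of \cite{O1}, realizes every signature. His manifolds have almost constant curvature, so their slopes are close to $0$.

Two results suggest that $1/3$ could be the largest slope. First, a negatively curved K\"ahler surface satisfies $c_2\le c_1^2\le 3c_2$, which is the inequality $\chi\ge3|\sigma|$. Second, Ville \cite{V} proved $\chi\ge3|\sigma|$ for every closed Riemannian 4-manifold with $-4\le K\le-1$. For aspherical manifolds the inequality fails: Capovilla \cite{Ca} constructed examples with $\chi=\sigma>0$. Those are assembled along cusp cross-sections and carry no negatively curved metric. Our result is the following.

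\noindent{\bf Main Theorem.} {\it There are constants $\delta>0$ and $A>1$ with the following property. Every rational number $s$ with $|s|\le\frac13+\delta$ is the slope of closed connected oriented Riemannian 4-manifolds with $-A\le K\le-1$ and with arbitrarily large Euler characteristic. In particular, there are closed negatively curved Riemannian 4-manifolds with $\chi<3\sigma$.}

The examples with $\chi<3\sigma$ are easy to describe. Let $\B$ be the complex hyperbolic plane, with curvature in $[-4,-1]$.

\noindent{\bf Addendum to Main Theorem.} {\it There is $\ell>0$ with the following property. Let $X=\B/\Gamma$ be a closed complex hyperbolic surface with no closed geodesic of length $\le\ell$. Let $c$ be an antiholomorphic involution of $X$ with fixed set $F\neq\emptyset$. Then $N=X/c$ is a smooth manifold with a negatively curved Riemannian metric, and}
$$\chi(N)-3\sigma(N)=2\chi(F)<0.$$

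\noindent{\bf Remarks.}

\noindent{\bf 1.} To our knowledge no closed nonpositively curved 4-manifold with $\chi<3|\sigma|$ was known. Nor, to our knowledge, were the slopes in negative curvature known to be dense in any interval.

\noindent{\bf 2.} By the results quoted above, the manifolds in the Addendum are not homotopy equivalent to quarter-pinched manifolds or to negatively curved K\"ahler surfaces. In particular $A>4$.

\noindent{\bf 3.} We do not determine the supremum of all slopes, and our $\delta$ is not explicit. The four-dimensional Singer conjecture, whose proof is announced in \cite{OA}, bounds the slopes by $1$. Our method does not approach the Hitchin--Thorpe value $2/3$, beyond which there would be no Einstein metric.

\noindent{\bf 4.} The idea of smoothing a cone singularity inside a wide tube is due to Gromov and Thurston \cite{GT}, in constant curvature. The slow deformation of the cross-section of a warped product is the trick of Farrell and Jones \cite{FJ}, developed much further in \cite{O2}. The additional step in our Lemma 1.1 is a change of speed in the radial direction, which makes these ideas work in arbitrary negatively curved funnels. Branched covers along complex curves were smoothed by K\"ahler methods in \cite{MS} and \cite{Z}.

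\noindent{\bf 5.} To obtain the slopes below $1/3$ we cut manifolds that are complex hyperbolic on most of their volume along real hyperbolic 3-manifolds. We then glue pieces with opposite orientations. That a closed real hyperbolic 3-manifold can occur at infinity in complex hyperbolic geometry was discovered by Schwartz \cite{Sch}.

Section 1 treats the slopes above $1/3$ and the Addendum. Section 2 treats the slopes in $[0,1/3)$. Together with complex hyperbolic surfaces and reversal of orientation, they prove the Main Theorem. The Appendix contains the proof of Lemma 1.1.

\vspace{.2in}
\noindent{\bf\large Section 1. Slopes above one third.}

For a family $k_r$ of metrics on a manifold $Y$ we write $k_r'$ for its derivative in $r$. The level sets of the metric $dr^2+k_r$ have second fundamental form $\frac12k_r'$. A {\it funnel} over $Y$ is a metric $dr^2+k_r$ on $Y\times[0,\infty)$ such that, for some constants $\kappa,b>0$,
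$$K\le-\kappa\qquad\mbox{and}\qquad 0<\tfrac12k_r'\le b\,k_r.$$
Suppose a metric $dr^2+k_r$ has curvature between two negative constants, and the level $r=0$ is strictly convex with bounded second fundamental form. Then it is a funnel, by the Riccati comparison.

All our metrics come from the next lemma. It assumes no relation between the two metrics induced on $Y$.

\noindent{\bf Lemma 1.1.} {\it Let $Y\times[0,\infty)$ be a funnel. Let $V$ be a negatively curved Riemannian manifold having $Y$ as a strictly convex boundary component. Let a group $G$ act isometrically and cocompactly on $V$, preserving $Y$ and all the metrics $k_r$. Then $V\cup_Y\big(Y\times[0,\infty)\big)$ has a $G$-invariant negatively curved metric that}
\begin{enumerate}
\item[(i)] {\it equals the funnel metric for large $r$,}
\item[(ii)] {\it is a constant multiple of the given metric on $V$, outside a small collar of $Y$.}
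\end{enumerate}

Here is the idea of the proof, which is given in the Appendix. Replacing $dr^2$ by $\lambda^{-2}dr^2$, with $\lambda\geq1$, keeps the curvature of a funnel negative. This remains true if $\lambda$ varies slowly. So, moving inwards from far away, we can make $\lambda$ as large as we please. The intrinsic geometry of the level sets then becomes negligible, and we can change it freely.

We apply the lemma to cone singularities. Let $P\subset\B$ be a complex line or a real plane, so that $P$ is totally geodesic. The normal exponential map identifies $\B$ with the normal bundle $\nu$ of $P$. For an integer $a\geq2$ let $\B_a$ be the $a$-fold cover of $\B$ branched along $P$. Let $\B_{1/2}$ be the quotient of $\B$ by the isometric involution with fixed set $P$, which acts as $-1$ on $\nu$.

In both cases $\B_a$ is the total space of a Euclidean plane bundle over $P$, whose circle bundle is the fiberwise cover or quotient of the circle bundle of $\nu$. This bundle inherits a connection from $\nu$. Away from $P$, the space $\B_a$ has a complex hyperbolic metric. Let $G$ be the group of all maps of $\B_a$ that cover, or are induced by, isometries of $\B$ preserving $P$. It acts by automorphisms of the bundle and of its connection, and it is transitive on $P$.

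\noindent{\bf Lemma 1.2.} {\it There are $\rho>0$ and a complete smooth $G$-invariant metric on $\B_a$, with curvature between two negative constants, that equals the complex hyperbolic metric at the points of $\B_a$ lying at distance $\geq\rho$ from $P$ in $\B$.}

\noindent{\bf Proof.} We first put a negatively curved metric on a small disc bundle. (Compare Anderson \cite{An}.) Let $g_0$ be the connection metric on $\B_a$, with flat fibers and with the given metric on $P$. Put $g_t=e^{t|v|^2}g_0$, where $|v|$ is the norm in the fiber. The zero section is totally geodesic for each $g_t$, since it is the fixed set of the fiberwise isometry $-1$. Let $\Pi$ be a 2-plane at a point of $P$, with orthonormal basis $e_1,e_2$. By the formula for a conformal change,
$$K_{g_t}(\Pi)=K_{g_0}(\Pi)-t\big(|e_1^\perp|^2+|e_2^\perp|^2\big),$$
where $\perp$ denotes the component normal to $P$. The first term is negative for $\Pi$ near $TP$. For all other $\Pi$ the bracket has a positive lower bound. So for large $t$ the metric $g_t$ is negatively curved along $P$, hence on $V=\{|v|\le\epsilon\}$ for small $\epsilon$. The set $V$ is a tube of constant radius about a totally geodesic submanifold, so its boundary is strictly convex.

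The part of $\B_a$ at complex hyperbolic distance $\geq1$ from $P$ is a funnel. Fiberwise scaling identifies its boundary $G$-equivariantly with $\partial V$. Apply Lemma 1.1. The curvature bounds follow from cocompactness. This proves the lemma.

\noindent{\bf Proof of the Addendum.} Take $\rho$ from Lemma 1.2, for a real plane and $a=1/2$, and put $\ell=4\rho$. The components of the preimage of $F$ in $\B$ are real planes. Each is the fixed set of an involution that lifts $c$. Suppose a point $x$ is within $\rho$ of two different such planes, with involutions $\iota$ and $\iota'$. Then $\iota\iota'$ is a nontrivial element of $\Gamma$ that moves $x$ by at most $4\rho$, contrary to hypothesis.

Hence the closed $\rho$-tube about $F$ is embedded, and its image in $N$ is locally modeled on $\B_{1/2}$, with transition maps in $G$. We use the metric of Lemma 1.2 on this image and the complex hyperbolic metric elsewhere. This makes $N$ a smooth negatively curved manifold, with curvature bounds independent of $X$. It is oriented, because $c$ preserves the orientation in complex dimension two.

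The invariants of such a quotient are classical, and we recall the computation. Clearly $\chi(X)=2\chi(N)-\chi(F)$. The real cohomology of $N$ is the $c$-invariant part of that of $X$. The map $c^*$ exchanges $H^{p,0}$ with $H^{0,p}$ and negates the K\"ahler class. Therefore $b_1(N)=h^{1,0}(X)$ and $b^+(N)=h^{2,0}(X)$. This gives
$$\chi(N)+\sigma(N)=2\big(1-b_1(N)+b^+(N)\big)=2\chi(\cO_X)=\tfrac12\big(\chi(X)+\sigma(X)\big).$$
Since $\chi(X)=3\sigma(X)$, we get
\begin{equation}
\chi(N)=\tfrac12\big(\chi(X)+\chi(F)\big),\qquad\sigma(N)=\tfrac12\big(\tfrac13\chi(X)-\chi(F)\big).\tag{1}
\end{equation}
So $\chi(N)-3\sigma(N)=2\chi(F)$. This is negative because $F$ is a closed surface of negative curvature. This proves the Addendum.

To obtain a whole interval of slopes we have to control the ratio $\chi(F)/\chi(X)$.

\noindent{\bf Lemma 1.3.} {\it There is a rational $\mu>0$ such that every rational number in $(0,\mu]$ equals $-\chi(F)/\chi(X)$ for pairs $(X,c)$ as in the Addendum, with $\chi(X)$ arbitrarily large.}

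\noindent{\bf Proof.} Let $l_1,\dots,l_6$ be real linear forms defining the six lines through pairs of four real points in general position in $\C P^2$. Let $X_0$ be the minimal resolution of the cover of $\C P^2$ given by $z_j^5=l_j$. Hirzebruch \cite{H} showed that $X_0$ is a closed complex hyperbolic surface $\B/\Gamma_0$. Complex conjugation gives an antiholomorphic involution $c_0$ of $X_0$, which has fixed points because real numbers have real fifth roots. Let $\Delta_0$ be the group of all lifts of $1$ and $c_0$ to $\B$. It contains $\Gamma_0$ with index two, and its nontrivial elements with fixed points are exactly its involutions.

We may assume $l_1+l_2+l_3=0$. Then $(z_1:z_2:z_3)$ is a dominant rational map from $X_0$ to the Fermat quintic curve $C$. It is holomorphic because $C$ has positive genus, and it commutes with conjugation. So it induces a homomorphism from $\Delta_0$ to the orbifold fundamental group of $C/\mathrm{conj}$. This homomorphism has image of finite index and sends involutions to reflections.

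The real locus of $C$ is one circle, so $C/\mathrm{conj}$ is a surface with $\chi=-5$ and one mirror circle. Killing the loop around this circle maps the orbifold group onto $\Z_2*\pi_1\Sigma$, where $\Sigma$ is a closed surface with $\chi=-4$. That group maps onto $\Z_2*\Z$. We obtain a homomorphism $\Delta_0\to\Z_2*\Z$ with image of finite index that kills no involution.

The group $\Delta_0$ is residually finite, and only finitely many conjugacy classes in $\Gamma_0$ have translation length $\le\ell$. So there is a finite index subgroup $\Gamma_1\subset\Gamma_0$, normal in $\Delta_0$, that contains no nontrivial element of these classes. Let $\Delta_1$ be generated by $\Gamma_1$ and one involution. It defines a pair $(X_1,c_1)$ as in the Addendum, with fixed set $F_1$. Put $\mu=-\chi(F_1)/\chi(X_1)$.

By the Kurosh theorem, the image of $\Delta_1$ in $\Z_2*\Z$ is a free product of a free group and of one or more copies of $\Z_2$. The free group is nontrivial because the image projects nontrivially to $\Z$. Hence there is a {\it surjection} $\Delta_1\to\Z_2*\Z$ that kills no involution.

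Let $0<p\le q$ be even integers. Let $\Z_2*\Z$ act on $q$ points so that a generator of $\Z$ is a $q$-cycle and the generator of $\Z_2$ has exactly $p$ fixed points. Let $\Delta\subset\Delta_1$ be a point stabilizer. The orbifold cover $\B/\Delta\to\B/\Delta_1$ has degree $q$, and there are exactly $p$ singular points over each singular point. So $X=\B/(\Delta\cap\Gamma_1)$ has an antiholomorphic involution with $\chi(X)=q\chi(X_1)$ and $\chi(F)=p\chi(F_1)$. The ratio $p/q$ is an arbitrary rational number in $(0,1]$, and $q$ can be taken arbitrarily large. This proves the lemma.

\noindent{\bf Proof of the Main Theorem for $s>1/3$.} Put $\delta=\mu$. For rational $s\in(\frac13,\frac13+\delta]$ the number $x=(s-\frac13)/(s+1)$ is a rational number in $(0,\mu]$. Take $(X,c)$ with $-\chi(F)/\chi(X)=x$. By (1), the manifold $X/c$ has Euler characteristic $\frac12(1-x)\chi(X)$ and slope $(\frac13+x)/(1-x)=s$.

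\vspace{.2in}
\noindent{\bf\large Section 2. Slopes below one third.}

For a compact oriented Riemannian 4-manifold $W$, let $\tau(W)$ be the integral of the Pontryagin form $p_1/3$. If $W$ is closed then $\tau(W)=\sigma(W)$. The next proposition provides our building blocks.

\noindent{\bf Proposition 2.1.} {\it For all large $m$ there are compact connected oriented Riemannian 4-manifolds $W_m$ with the following properties.}
\begin{enumerate}
\item[{\bf(1)}] {\it Their curvatures lie between two negative constants independent of $m$.}
\item[{\bf(2)}] {\it $W_m$ has $n_m\geq2$ boundary components. Each has a neighborhood that is isometric, preserving orientation, to one fixed collar of constant curvature with totally geodesic boundary.}
\item[{\bf(3)}] {\it $\chi(W_m)/n_m\to\infty$ and $\tau(W_m)/\chi(W_m)\to1/3$.}
\end{enumerate}

\noindent{\bf Proof of the Main Theorem for $0\le s<1/3$, assuming Proposition 2.1.} Write $e_m=\chi(W_m)/n_m$ and $\tau_m=\tau(W_m)/n_m$. Fix $j$ with $e_j>0$. Let $x\in[0,1]$ be rational and let $n$ be a sufficiently divisible positive integer. Take copies of $W_m$ with $xn$ boundary components in all, and copies of $W_j$ with $(1-x)n$ boundary components in all. Glue these $n$ components to the $n$ boundary components of $n/n_j$ copies of $W_j$ with reversed orientation. By (2) the result is a closed oriented smooth Riemannian manifold $N$.

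We can make $N$ connected. Every piece has at least two boundary components, so each component of the gluing graph has a nonseparating edge. Exchanging the partners along two such edges, in different components, joins those components.

We have $\chi(N)=n\big(xe_m+(2-x)e_j\big)$ and $\sigma(N)=nx(\tau_m-\tau_j)$. Taking $x=1$ shows that $\tau_m-\tau_j$ is rational. So the slope
$$f(x)=\frac{x(\tau_m-\tau_j)}{xe_m+(2-x)e_j}$$
is a fractional linear function with rational coefficients, and $f(0)=0$. By (3) we have $f(1)>s$ for large $m$. Hence $f(x)=s$ for a rational $x\in[0,1]$. As $n$ can be arbitrarily large, this proves the Main Theorem assuming Proposition 2.1.

The manifolds $W_m$ will be branched covers of complex hyperbolic surfaces, with some balls removed from the base. We first describe the branch locus inside one such ball.

\noindent{\bf A pentagon of complex lines.} Let $\phi=(1+\sqrt5)/2$. We realize $\B$ as the space of negative lines of the Hermitian form
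$$h(z,z)=-\phi|z_0|^2+|z_1|^2+|z_2|^2.$$
Consider the vectors
$$v_1=(0,-1,0),\quad v_2=(0,0,-1),\quad v_3=(1,\phi,0),\quad v_4=(\phi,\phi,\phi),\quad v_5=(1,0,\phi).$$
With indices mod 5 they satisfy
$$h(v_i,v_i)=1,\qquad h(v_i,v_{i+1})=0,\qquad h(v_i,v_{i+2})=-\phi.$$
So the complex lines $L_i=v_i^\perp$ are the complexified sides of a regular right-angled pentagon in the real plane. Let $o$ be its center. Their circles at infinity $K_i\subset\bS^3=\partial\B$ are pairwise disjoint, since $|h(v_i,v_j)|\neq1$ for $i\ne j$.

\noindent{\bf Lemma 2.2.} {\it For large $d$, the $(\Z_d)^5$-cover $Y$ of $\bS^3$, branched with order $d$ along each $K_i$, is a closed hyperbolic 3-manifold.}

\noindent{\bf Proof.} Identify $\B$ with the unit ball in $\C^2$ so that $o=0$ and the real plane lies in $\R^2$. Then $L_i=\{l_i=t\}$, where $0<t<1$ and the $l_i$ are pairwise independent real linear forms of norm one. The circle $K_i$ bounds the disc $D_i=\{z\in\bS^3:l_i(z)\in[t,1]\}$. This disc meets the real circle $\bS^3\cap\R^2$ in an arc.

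For $i\ne j$, a point of $D_i\cap D_j$ is real. So $D_i\cap D_j$ is empty unless $j=i\pm1$. In that case the discs cross transversally along one arc from $K_i$ to $K_j$, that is, in a clasp. Thus $\bigcup K_i$ is a closed chain of five rings along the unknotted real circle. All such chain links with five components are hyperbolic, whatever their twisting (\cite{NR}, Theorem 5.1). By Thurston's hyperbolic Dehn surgery theorem \cite{T}, the orbifold with order $d$ along each $K_i$ is hyperbolic for large $d$. The manifold $Y$ covers this orbifold. This proves the lemma.

Fix such a $d$. Take $\rho$ from Lemma 1.2, for a complex line and $a=d$, and let $T_i$ be the closed $\rho$-tube about $L_i$. Let $\widehat\B\to\B$ be the $(\Z_d)^5$-cover branched along the $L_i$. For large $R$ the tubes $T_i$ are disjoint outside the open ball $B(o,R)$, and the preimage $E\subset\widehat\B$ of $\B-B(o,R)$ is homeomorphic to $Y\times[0,\infty)$. Give $E$ the metric of Lemma 1.2 over the tubes and the complex hyperbolic metric elsewhere. This is well defined because the metric of Lemma 1.2 is invariant under deck transformations.

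\noindent{\bf Lemma 2.3.} {\it Outside a compact set, $E$ is a funnel over a closed 3-manifold $Y'$ that admits a hyperbolic metric.}

\noindent{\bf Proof.} We construct a proper function with positive definite Hessian on $E$, enlarging $R$ when necessary.

Consider the model $\B_d$ of Lemma 1.2 for the line $L_i$. It is a Hadamard manifold. Let $u_i$ be the distance in this model to a fixed point of $L_i$. This function is deck invariant, so it descends to $\B$ and lifts to $E$. Wherever $E$ is locally isometric to this model, and away from the base point, $e^{u_i}$ has positive definite Hessian.

Choose pairwise disjoint compact neighborhoods $U_i$ of the circles $K_i$ in the closed ball, and smaller compact neighborhoods $U_i'\subset\mathrm{int}\,U_i$. Far from $o$ we have $T_i\subset U_i'$. The nearest point projection of $\B-U_i'$ to $L_i$ has bounded image. Also, the model metric is complex hyperbolic outside $T_i$. So on $\B-U_i'$ the three functions $u_i$, $\dist(\cdot,L_i)$ and $\dist(\cdot,o)$ differ by bounded amounts. Let $M$ be a bound for $|u_i-\dist(\cdot,o)|$ there, for all $i$.

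Let $\psi$ be a smooth function on the closed ball that equals $-M-2$ near $\bigcup U_i'$ and equals $M+2$ near the closure of the complement of $\bigcup U_i$. Put $u_0=\dist(\cdot,o)+\psi$.

We claim that $d\psi$ and $\Hess\psi$ tend to zero at infinity in the complex hyperbolic metric. Indeed, in Euclidean terms, a vector $v$ at $z$ of complex hyperbolic length one satisfies $|v|^2\le1-|z|^2$ and $|\langle v,z\rangle|\le1-|z|^2$. So both $v$ and the Christoffel term $2\langle v,z\rangle v/(1-|z|^2)$ tend to zero, which gives the claim. For $r=\dist(\cdot,o)$ the form $\Hess r+dr^2$ is at least the metric. Hence $e^{u_0}$ has positive definite Hessian far from $o$, outside the tubes.

Let $\mathrm{max}^*(x,y)$ be a smooth convex function that equals $\max(x,y)$ for $|x-y|\geq1$ and whose partial derivatives are nonnegative with sum one. Define $u$ on $E$ by
$$u=\begin{cases}e^{u_i}&\mbox{over }U_i',\\ \mathrm{max}^*(e^{u_i},e^{u_0})&\mbox{over }U_i-U_i',\\ e^{u_0}&\mbox{elsewhere.}\end{cases}$$
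For large $R$ the choice of $\psi$ makes $u$ smooth. It is proper and has positive definite Hessian.

Take a regular value $t_0>\max_{\partial E}u$. All critical points of $u$ have index zero, so components of $\{u\le t\}$ never merge for $t\geq t_0$. Since $E$ is connected, there is no critical point above $t_0$. So $E'=\{u\geq t_0\}$ is a product $Y'\times[0,\infty)$, where $Y'=\{u=t_0\}$. Both $E'$ and $E$ are product neighborhoods of the same end. Hence $Y'$ is homotopy equivalent to $Y$, and therefore hyperbolic \cite{GMT}.

Finally, $Y'$ is strictly convex and the curvature is negative, so the outward normal geodesics have no focal points. Along them $u$ increases at least at a fixed linear rate. So the normal exponential map $Y'\times[0,\infty)\to E'$ is a proper local diffeomorphism with one sheet over $Y'$, hence a diffeomorphism. The curvature of $E'$ lies between two negative constants, so $E'$ is a funnel. This proves the lemma.

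Apply Lemma 1.1, with trivial $G$, to this funnel and to $V=Y'\times[0,1]$ with the metric $dt^2+\cosh^2t\,g_{\rm hyp}$. We obtain a negatively curved manifold $Z$ whose boundary $Y'\times\{0\}$ is totally geodesic and has a collar of constant curvature. Fix $R_1>R$ so large that the part of $E$ over $\B-B(o,R_1)$ is contained isometrically in $Z$. Let $Z_1$ be the compact closure of the rest of $Z$.

\noindent{\bf Closing up the pentagon.} Let $\cO=\Z[e^{2\pi i/5}]$, which contains the unit $\phi$. The form $h$ is unimodular on $\cO^3$, and its Galois conjugate under $\sqrt5\mapsto-\sqrt5$ is positive definite. So for $m\geq3$ the congruence group
$$\Gamma_m=\{g\in SU(h,\cO):g\equiv1\bmod m\}$$
is a torsion-free cocompact arithmetic lattice of simple type. Put $X_m=\B/\Gamma_m$. The next lemma says that translates of the lines $L_i$ come close to each other only as parts of a translate of the whole pentagon. The use of congruences is in the spirit of Millson and Raghunathan \cite{MR}.

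\noindent{\bf Lemma 2.4.} {\it Given $D>0$, the following holds for large $m$. If $\gamma,\gamma'\in\Gamma_m$ and $\dist(\gamma L_i,\gamma'L_j)\le D$, then there is $g\in\Gamma_m$ with $gL_i=\gamma L_i$ and $gL_j=\gamma'L_j$.}

\noindent{\bf Proof.} Put $v=\gamma v_i$ and $w=\gamma'v_j$. The number $\alpha=h(v,w)-h(v_i,v_j)$ lies in $m\cO$. The distance bound gives $|h(v,w)|\le\cosh D$, so $|\alpha|\le\cosh D+2$. At the definite place the Cauchy--Schwarz inequality bounds the conjugate of $\alpha$ by $2$. So the norm of $\alpha$ is at most $4(\cosh D+2)^2$. A nonzero element of $m\cO$ has norm at least $m^4$. Hence $\alpha=0$ for large $m$.

If $i=j$ then $h(v-w,v-w)=0$. So $v=w$ by definiteness of the conjugate form, and we take $g=\gamma$.

Suppose $i\ne j$. For $x,y\in\cO^3$ define $x*y\in\cO^3$ by $h(z,x*y)=\det(x,y,z)$ for all $z$. This vector is orthogonal to $x$ and $y$, and
$$\det(x,y,x*y)=h(x*y,x*y)=-\phi^{-1}\big(h(x,x)h(y,y)-|h(x,y)|^2\big).$$
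For $(x,y)=(v_i,v_j)$ the bracket is $1$ or $1-\phi^2=-\phi$, which is a unit. So $(v_i,v_j,v_i*v_j)$ is a basis of $\cO^3$. The triple $(v,w,v*w)$ has the same Gram matrix and the same determinant, and it is congruent to this basis mod $m$. The linear map $g$ taking the first triple to the second therefore lies in $\Gamma_m$. This proves the lemma.

Take $D$ much larger than $R_1$ and $\rho$. The lemma has the following consequences for large $m$.
\begin{enumerate}
\item[(a)] Each $L_i$ projects to a closed embedded curve $S_i\subset X_m$ with an embedded tube of radius $D/2$.
\item[(b)] The only translates of the tubes $T_i$ that meet the closed ball $\bar B(o,R_1)$ are $T_1,\dots,T_5$.
\item[(c)] This ball embeds in $X_m$. Indeed, by (b), an element that moves the ball to meet itself preserves each $L_i$. It then fixes the point $L_1\cap L_2$, so it is trivial.
\item[(d)] Outside the image of this ball, the $\rho$-tubes about the $S_i$ are pairwise disjoint. Indeed, two different translates of tubes can only meet in a translate of some $T_i\cap T_j\subset B(o,R)$.
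\end{enumerate}

We need one more known result.

\noindent{\bf Theorem 2.5} (Stover--Toledo \cite{ST}, Section 5). {\it Let $X$ be the quotient of $\B$ by a torsion-free cocompact congruence arithmetic lattice of simple type. Let $S\subset X$ be a smooth embedded totally geodesic complex curve, and let $d\geq2$. Then some finite cover of $X$ has a $d$-fold cyclic cover that is totally branched along the preimage of $S$ and unbranched elsewhere.}

\noindent{\bf Proof of Proposition 2.1.} Apply Theorem 2.5 to each $S_i$. Pass to a connected cover $X_m'\to X_m$, of finite degree $n_m\geq2$, that factors through all five of the resulting finite covers. The fiber product of the five cyclic covers is a $(\Z_d)^5$-cover $\widehat X_m\to X_m'$.

The ball $B(o,R_1)\subset X_m$ has $n_m$ disjoint lifts to $X_m'$. The first homology of the complement of the five lines in the ball is freely generated by their meridians. So over each lift, $\widehat X_m$ is a copy of the corresponding part of $\widehat\B$. Replace each of these parts by a copy of $Z_1$. On the remainder, use the metric of Lemma 1.2 over the $\rho$-tubes and the complex hyperbolic metric elsewhere. By (a)--(d) these fit together to give a smooth Riemannian manifold $W_m$, which we orient by the complex structure. It is connected because $Y$ is connected.

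Property (2) holds by construction. Property (1) holds because $W_m$ is locally isometric to $\B$, to the model $\B_d$, or to a fixed compact part of $Z$.

For (3), put $y_m=1+\sum_i\mathrm{area}(S_i)$. Since $D$ can be taken arbitrarily large as $m\to\infty$, statement (a) gives $y_m/\mathrm{vol}(X_m)\to0$. The region where we changed $\widehat X_m$ has volume $O(n_my_m)$, both before and after the change. The Gauss--Bonnet and Pontryagin integrands are uniformly bounded by (1). The Gauss--Bonnet formula has no boundary term, by (2). Hence
$$\chi(W_m)/n_m=d^5\chi(X_m)+O(y_m),\qquad\tau(W_m)/n_m=\tfrac13d^5\chi(X_m)+O(y_m).$$
Since $\chi(X_m)$ is a fixed positive multiple of $\mathrm{vol}(X_m)$, property (3) follows. This proves Proposition 2.1.

Only finitely many local models were used in Sections 1 and 2. So after one common rescaling, all the manifolds constructed satisfy $-A\le K\le-1$ for a single constant $A$. This completes the proof of the Main Theorem.

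\vspace{.2in}
\noindent{\bf\large Appendix. Proof of Lemma 1.1.}

All the constructions below are $G$-invariant. All the estimates are uniform in $Y$, by cocompactness.

\noindent{\bf A.1. Changing the radial speed.} Let $k=k_r$ be a family of metrics on $Y$ and write $S=\frac12k'$. For a positive function $\lambda(r)$ put
$$g_\lambda=\lambda^{-2}dr^2+k_r.$$
Every tangent 2-plane is spanned by vectors $u$ and $w=v+a\,\partial_r$, where $u,v$ are tangent to $Y$, $|u|=1$ and $v\perp u$. Let $R_\lambda$ be the value of the curvature tensor of $g_\lambda$ on $(u,w,w,u)$, with the sign of the sectional curvature.

The unit normal of the level sets is $\lambda\partial_r$, and their second fundamental form is $\lambda S$. So the Gauss, Codazzi and Riccati equations give
\begin{equation}
R_\lambda=R^{k}(u,v,v,u)-\lambda^2\mathsf{D}(u,v)+2a\,\mathsf{C}(u,v)-a^2\mathsf{P}(u)-a^2\frac{\lambda'}{\lambda}S(u,u).\tag{2}
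\end{equation}
Here $R^k$ is the curvature tensor of $k_r$, and
$$\mathsf{D}(u,v)=S(u,u)S(v,v)-S(u,v)^2,\qquad\mathsf{P}(u)=\tfrac12k''(u,u)-|k^{-1}Su|^2.$$
The Codazzi term $\mathsf{C}(u,v)$ is linear in $v$ and does not depend on $\lambda$.

Call the family $k_r$ {\it admissible} if $k'$ and $\mathsf{P}$ are positive definite. This holds whenever $g_1$ is negatively curved with strictly convex levels. Observe that
$$\mathsf{P}(u)=\min_{z\in TY}Q(u,z),\qquad\mbox{where}\qquad Q(u,z)=\tfrac12k''(u,u)-k'(u,z)+k(z,z).$$
So $k_r$ is admissible exactly when $k'$ and $Q$ are positive definite. Both forms depend {\it linearly} on the family.

\noindent{\bf Lemma A.1.1.} {\it If $k_r$ is admissible on a compact interval, then $g_\Lambda$ is negatively curved there for all large constants $\Lambda$.}

\noindent{\bf Proof.} By (2) there are constants $\alpha,M>0$, independent of $\Lambda$, with
$$R_\Lambda\le(M-\Lambda^2\alpha)|v|^2+2M|a||v|-\alpha a^2.$$
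For large $\Lambda$ the right side is negative definite in $(|v|,|a|)$. This proves the lemma.

\noindent{\bf Lemma A.1.2.} {\it Suppose $g_1$ has $K\le-\kappa<0$ and $S>0$. If $\lambda\geq1$ and $-\frac{\lambda'}{\lambda}S\le\frac\kappa2k$, then $g_\lambda$ is negatively curved.}

\noindent{\bf Proof.} We have $\mathsf{D}\geq0$, so by (2)
$$R_\lambda=R_1-(\lambda^2-1)\mathsf{D}(u,v)-a^2\frac{\lambda'}{\lambda}S(u,u)\le-\kappa(|v|^2+a^2)+\frac\kappa2a^2<0.$$
This proves the lemma.

\noindent{\bf Lemma A.1.3.} {\it Let $k_r$ be continuous, and smooth and admissible on each of the two sides $r\le0$ and $r\geq0$. Suppose the jump $J=k'_{0+}-k'_{0-}$ is positive definite. Then $k_r$ can be changed in an arbitrarily small neighborhood of $r=0$ to a smooth admissible family.}

\noindent{\bf Proof.} Let $k^\epsilon$ be the convolution of $k$, in the variable $r$, with a nonnegative mollifier $\theta_\epsilon$. Its first derivative is the convolution of $k'$. Its second derivative is the convolution of the piecewise second derivative of $k$, plus $\theta_\epsilon J\geq0$. By linearity, $k^\epsilon$ is admissible near $0$.

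Fix a cutoff function $\zeta(r)$ with small support that equals $1$ near $0$. On the support of $\zeta'$ we have $k^\epsilon\to k$ in $C^2$. So $k+\zeta(k^\epsilon-k)$ is admissible for small $\epsilon$. This proves the lemma.

\noindent{\bf A.2. Proof of Lemma 1.1.} Let $\bar g$ be the metric induced on $Y$ by $V$. We bring both sides, up to scale, to the model
$$g_*=dt^2+e^{2t}\bar g.$$

\noindent{\it The inner side.} A collar of $Y$ in $V$ has the form $dr^2+j_r$, $-\eta\le r\le0$, where $j_r$ is admissible and $j_0=\bar g$. Extend the family to $r\geq0$ by $j_r=e^{2\beta r}\bar g$. This extension is admissible, and for large $\beta$ the jump of $j'$ at $0$ is positive definite. Smooth it inside $|r|<\eta/4$ by Lemma A.1.3.

For a large constant $\Lambda_0$, the metric $\Lambda_0^{-2}dr^2+j_r$ is negatively curved on $r\geq-\eta/2$. Indeed, the estimate in Lemma A.1.1 is uniform on this unbounded interval: for $j_r=e^{2\beta r}\bar g$ we have $\mathsf{C}=0$, $\mathsf{D}=\beta^2|v|^2$, $\mathsf{P}=\beta^2$, and the curvature of $j_r$ is bounded.

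Let $\lambda$ be nondecreasing, equal to $1$ near $-\eta$ and equal to $\Lambda_0$ for $r\geq-\eta/2$. By Lemma A.1.2, the metric $\lambda^{-2}dr^2+j_r$ is negatively curved on $[-\eta,-\eta/2]$ as well. Now multiply the whole metric by $(\beta\Lambda_0)^2$ and put $t=\beta r+\log(\beta\Lambda_0)$. We obtain a negatively curved manifold $V_*$ that satisfies (ii) and whose end is $Y\times[t_0,\infty)$ with the metric $g_*$, for some $t_0$.

\noindent{\it The outer side.} Choose $\epsilon>0$ with $2\epsilon k_0<k_0'$. Extend the funnel family to $r\le0$ by $k_r=e^{2\epsilon r}\bar g_r$. Here $\bar g_r$ is a convex combination of $k_0$ and $\bar g$ that equals $k_0$ for $r\geq-1$ and equals $\bar g$ for $r\le-L+1$.

If $\bar g_r$ did not depend on $r$ we would have $k'=2\epsilon k$ and $Q(u,z)=\epsilon^2|u|^2+|z-\epsilon u|^2$. So the extension is admissible provided $L$ is large and $\bar g_r$ varies slowly. The jump of $k'$ at $0$ is positive definite. Smooth it inside $|r|<1/2$ by Lemma A.1.3. The family $k_r$, $r\geq-L$, is now fixed.

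By Lemma A.1.1, the metric $g_\Lambda$ is negatively curved on $[-L,1]$ for {\it every} large constant $\Lambda$. Given such a $\Lambda$, choose a nonincreasing function $\lambda$ with
$$\lambda=\Lambda\mbox{ for }r\le1,\qquad\lambda=1\mbox{ for large }r,\qquad|\lambda'/\lambda|\le\frac{\kappa}{2b}.$$
This is possible because the funnel is infinitely long. By Lemma A.1.2, the metric $g_\lambda$ is negatively curved on $r\geq1$ too, and it equals the funnel metric for large $r$. On $[-L,-L+1]$ we have
$$g_\lambda=(\epsilon\Lambda)^{-2}g_*,\qquad\mbox{with}\qquad t=\epsilon r+\log(\epsilon\Lambda).$$

\noindent{\it Gluing.} Take $\Lambda$ so large that $t_1=-\epsilon L+\log(\epsilon\Lambda)>t_0$. Cut off the end of $V_*$ at $t=t_1$, multiply its metric by $(\epsilon\Lambda)^{-2}$, and attach it to $\big(Y\times[-L,\infty),g_\lambda\big)$. The two metrics match smoothly. After reparametrizing a collar, the result is a negatively curved metric on $V\cup_Y\big(Y\times[0,\infty)\big)$ that satisfies (i) and (ii). This proves Lemma 1.1.

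\end{document}
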